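\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\act}{\curvearrowright}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ent}{\mathrm H}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title[Cocycle superrigidity and amenable normal subgroups]{Cocycle superrigidity for Bernoulli actions of groups with an infinite amenable normal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-amenable countable group with an infinite amenable normal subgroup. We prove that every cocycle from a Bernoulli action of $G$ to a countable group is cohomologous to a homomorphism. In particular, the Bernoulli actions of $\mathbb Z\wr\mathbb F_2$ are orbit equivalence superrigid, which answers a question recorded by Kerr and Li. For residually finite targets, we prove cocycle superrigidity for every non-amenable group that has a free sofic action of cost one. This covers the non-amenable sofic groups of fixed price one and the non-amenable residually finite groups of rank gradient zero.
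\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $G$ be a countably infinite group and $(K,\kappa)$ a non-trivial standard probability space. The shift $G\act(K,\kappa)^G$ is the {\it Bernoulli action} with base $K$. Popa discovered that for many groups this action has only the obvious cocycles, and so can be recovered from its orbit equivalence relation. His theorems apply when $G$ has an infinite normal subgroup with the relative property (T) \cite{Po05}, and when $G$ is the product of a non-amenable group and an infinite group \cite{Po06}.

To determine the extent of this phenomenon is Problem IV of \cite{Io18}. Peterson and Sinclair proved it for groups whose von Neumann algebra is $L^2$-rigid, and showed that it fails for circle valued cocycles if the first $\ell^2$-Betti number is positive \cite{PS12}. It holds for non-amenable inner amenable groups \cite{TD14}. A relative form of it is invariant under measure equivalence, and holds for non-amenable lattices in products of non-compact groups \cite{BTD18}.

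One of the oldest classes of groups with vanishing $\ell^2$-Betti numbers is missing from this list: the groups with an infinite amenable normal subgroup. The test case is the wreath product $\mathbb Z\wr\mathbb F_2$. It has the Haagerup property, it is not inner amenable, and its infinite subgroups have amenable centralizers. Kerr and Li record as an open question whether its Bernoulli actions are orbit equivalence superrigid \cite[Introduction]{KL19}.

\subsection{Cocycle superrigidity}
We answer this question by treating the whole class. Let $G\act(X,\mu)$ be a probability measure preserving (p.m.p.) action and $\Delta$ a countable group. A {\it cocycle} is a measurable map $w:G\times X\to\Delta$ with $w(gh,x)=w(g,hx)w(h,x)$ almost everywhere. It is {\it cohomologous} to each cocycle $\varphi(gx)w(g,x)\varphi(x)^{-1}$, where $\varphi:X\to\Delta$ is measurable. We say that $w$ {\it untwists} if it is cohomologous to a homomorphism $G\to\Delta$.

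\begin{definition}
An infinite subgroup $H<G$ is {\it wq-normal} if, for every subgroup $I$ with $H\subseteq I\subsetneq G$, there is $g\in G\setminus I$ such that $I\cap g^{-1}Ig$ is infinite.
\end{definition}

\begin{main}\label{A}
Let $G$ be a non-amenable countable group with an infinite amenable normal subgroup. Let $G\act(X,\mu)$ be a Bernoulli action and $\Delta$ a countable group.

Then every cocycle $w:G\times X\to\Delta$ is cohomologous to a homomorphism.

The same holds for every countable group that contains such a group as a wq-normal subgroup.
\end{main}

\begin{example}
Theorem \ref{A} applies to $A\wr\Lambda$ whenever $A\neq\{1\}$ is amenable and $\Lambda$ is non-amenable, for instance to $\mathbb Z\wr\mathbb F_2$ and $(\mathbb Z/2\mathbb Z)\wr\mathbb F_2$. More generally, it applies to $N\rtimes\Lambda$ for any action of $\Lambda$ on an infinite amenable group $N$.
\end{example}

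\begin{remark}
We do not assume that $G$ is finitely generated or sofic. Countable targets are the ones needed for orbit equivalence. The theorems of \cite{Po05,Po06,PS12,TD14} allow all targets in Popa's larger class $\mathcal U_{\rm fin}$, and we do not obtain that generality.
\end{remark}

If the target is residually finite, then no normal subgroup is needed. Recall that the {\it cost} of a p.m.p. equivalence relation is the infimum of $\sum_i\mu(\operatorname{dom}\varphi_i)$ over the families of partial isomorphisms $(\varphi_i)$ that generate it \cite{Ga00}. Sofic equivalence relations are reviewed in Section \ref{soficsec}.

\begin{main}\label{B}
Let $G$ be a non-amenable countable group. Assume that $G$ has a free p.m.p. action whose orbit equivalence relation is sofic and has cost one. Let $G\act(X,\mu)$ be a Bernoulli action and $\Delta$ a countable residually finite group.

Then every cocycle $w:G\times X\to\Delta$ is cohomologous to a homomorphism.
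\end{main}

\begin{example}
Bernoulli actions of sofic groups are sofic \cite{EL10}. Hence Theorem \ref{B} applies to all non-amenable sofic groups of fixed price one.
\end{example}

\begin{example}
Let $G$ be non-amenable, finitely generated and residually finite. Assume that $\inf_H(d(H)-1)/[G:H]=0$, where $H$ ranges over the finite index subgroups and $d(H)$ is the least number of generators of $H$. By \cite{AN12}, the action of $G$ on its profinite completion has cost one. This action is free and sofic, so Theorem \ref{B} applies.

The assumption on ranks holds if a finite index subgroup of $G$ maps onto $\mathbb Z$ with finitely generated kernel. Examples are the groups $\mathbb F_n\rtimes\mathbb Z$ for $n\geq2$ and, by \cite{Ki20}, all non-amenable finitely generated virtually RFRS groups with vanishing first $\ell^2$-Betti number.
\end{example}

\subsection{Orbit equivalence superrigidity}
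Two free ergodic p.m.p. actions are {\it orbit equivalent} (OE) if their orbit equivalence relations are isomorphic. They are {\it stably orbit equivalent} (SOE) if this is so after restricting to non-null sets. They are {\it conjugate} if they are isomorphic after an identification of the acting groups.

\begin{mcor}\label{C}
Let $G\act(X,\mu)$ be as in Theorem \ref{A}, and assume that $G$ has no non-trivial finite normal subgroup. Let $\Delta\act(Y,\nu)$ be a free ergodic p.m.p. action of a countable group.

If the two actions are SOE, then $\Delta\act Y$ is induced from an action conjugate to $G\act X$. If they are OE, then they are conjugate.

In particular, this holds for $G=\mathbb Z\wr\mathbb F_2$.
\end{mcor}

\begin{mcor}\label{D}
Let $G\act(X,\mu)$ be as in Theorem \ref{B}, and assume that $G$ has no non-trivial finite normal subgroup. Then the conclusions of Corollary \ref{C} hold whenever $\Delta$ is residually finite.
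\end{mcor}

\subsection{Comments on the proofs}
The starting point is an idea that Gaboriau, Ioana and Tucker-Drob used for translation actions of product groups \cite[Lemma 3.1]{GITD16}, building on \cite{GTD15}. When a property of a cocycle is carried along a long word by the cocycle identity, a little measure is lost at every letter. Strong ergodicity restores that measure after each step, so the losses do not add up. In \cite{GITD16} the strongly ergodic group commutes with the subgroup under study. In Lemma \ref{growth} we run the argument for a group that merely normalizes it. We find that, at most points, the cocycle takes values of word length $O(j)$ on exponentially many elements of the normal subgroup.

Amenability then allows us to describe the cocycle, approximately and up to cohomology, by a partition of small entropy. Coding a cocycle along a sparse graph is an idea of Austin \cite{Au16}, developed by Kerr and Li \cite{KL19}. Those papers assume that the cocycle is integrable or has finite entropy, and Lemma \ref{growth} replaces that assumption.

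Our main technical result, Lemma \ref{maintech}, shows that a cocycle with such descriptions is uniformly close to its small deformations. It combines a reconstruction argument, in the spirit of the Kesten--Stigum bound \cite{KS66}, with a relative version of Kerr's theorem that Bernoulli actions of sofic groups have completely positive entropy \cite{Ke14}. Popa's malleability argument \cite{Po05} then untwists the cocycle.

\section{Cocycle rigidity and entropy for Bernoulli actions}

We first collect the untwisting criteria that we need. We then show that a partition of small entropy carries little information about a Bernoulli action.

\subsection{Untwisting criteria}
The following result is due to Popa \cite[Theorem 3.1]{Po05} and Furman \cite[Theorem 3.4]{Fu07}. In this form it is \cite[Lemma 1.1]{BTD18}, with trivial base.

\begin{theorem}\label{PF}
Let $H\act X_0$ and $H\act X_1$ be p.m.p. actions, the second one weakly mixing. Let $w_i:H\times X_i\to\Delta$, $i=0,1$, be cocycles into a countable group. If their lifts to $X_0\times X_1$ are cohomologous, then both untwist.
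\end{theorem}

Apply this with $X_0=K^G$, $X_1=[0,1]^G$ and $w_1$ a homomorphism. It shows that Theorems \ref{A} and \ref{B} need only be proved for an atomless base. Until Section \ref{OE} we therefore let $X=\mathbb R^G$, with $\mu$ the product of standard Gaussian measures. For a cocycle $w:G\times X\to\Delta$ and $t\in[0,1]$, put
\[
a_t(g)=(\mu\times\mu)\big(\{(x,y)\mid w(g,x)=w(g,tx+\sqrt{1-t^2}\,y)\}\big).
\]
Rotations act continuously on $L^2(X\times X)$, so $a_t(g)\to1$ as $t\to1$, for each $g\in G$. The next lemma consists of standard arguments from \cite{Po05,Fu07}.

\begin{lemma}\label{untwist}
Let $H<G$ be an infinite subgroup.
\begin{enumerate}
\item If $t=\cos(\frac{\pi}{2m})$ for an integer $m\geq1$, and $a_t(h)\geq\frac9{10}$ for all $h\in H$, then the restriction of $w$ to $H$ untwists.
\item If the restriction of $w$ to $H$ untwists and $H$ is wq-normal, then $w$ untwists.
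\end{enumerate}
\end{lemma}

{\it Proof.} (1) Let $R(x,y)=(tx+\sqrt{1-t^2}\,y,\;ty-\sqrt{1-t^2}\,x)$. This map preserves $\mu\times\mu$ and commutes with $G$. Define cocycles for $H\act X^2$ by $w_0(h,(x,y))=w(h,x)$ and $w_k(h,\omega)=w_0(h,R^k\omega)$. Let $H$ act on $X^2\times\Delta$ by
\[
h(\omega,d)=(h\omega,\;w_1(h,\omega)\,d\,w_0(h,\omega)^{-1}).
\]
The indicator $f$ of $X^2\times\{1\}$ satisfies $\|hf-f\|_2^2\leq\frac15$ for all $h\in H$. The vector $\eta$ of least norm in the closed convex hull of $Hf$ is invariant, and $\|\eta-f\|_2<\frac12$. So, on a non-null set of $\omega$, the function $\eta(\omega,\cdot)$ attains its maximum at a unique point $\varphi(\omega)\in\Delta$. By ergodicity this holds almost everywhere, and $\varphi(h\omega)=w_1(h,\omega)\varphi(\omega)w_0(h,\omega)^{-1}$.

Thus $w_0$ and $w_1$ are cohomologous. Composing with powers of $R$, we see that $w_0$ is cohomologous to $w_m$. Since $w_m(h,(x,y))=w(h,y)$, Theorem \ref{PF} applies.

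(2) We may assume that the subgroup $I=\{g\mid w(g,\cdot)\text{ is constant}\}$ contains $H$. Suppose that $I_0=I\cap g^{-1}Ig$ is infinite. For $h\in I_0$ we have $w(g,hx)=w(ghg^{-1},gx)\,w(g,x)\,w(h,x)^{-1}$, and the outer factors are constant. So $I_0$ permutes the level sets of $w(g,\cdot)$. A non-null level set is fixed by a finite index subgroup of $I_0$, hence is co-null by mixing. Thus $g\in I$, and it follows that $I=G$. \hfill$\blacksquare$

\subsection{Partitions of small entropy}\label{soficsec}
Let $\Gamma$ be a countable group of measure preserving transformations of $(Z,\zeta)$. Its orbit equivalence relation is {\it sofic} \cite{EL10} if, for every finite partition $\mathcal P$ of $Z$, there are finite sets $V_k$, maps $\sigma_k:\Gamma\to\operatorname{Sym}(V_k)$ and colorings $V_k\to\mathcal P$ with the following properties, for a uniformly random $v\in V_k$.
\begin{itemize}
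\item For all $\gamma,\gamma'\in\Gamma$, the probability that $\sigma_k(\gamma)\sigma_k(\gamma')v=\sigma_k(\gamma\gamma')v$ tends to $1$.
\item For every finite $D\subseteq\Gamma$, the joint law of the colors of the points $(\sigma_k(\gamma)v)_{\gamma\in D}$ and of the coincidences among them converges to the corresponding law for $(\gamma z)_{\gamma\in D}$.
\end{itemize}
This property depends only on the equivalence relation.

Let $G\act(Z,\zeta)$ be a free p.m.p. action and $\Gamma$ a countable subgroup of its full group. Write $\gamma z=g(\gamma,z)z$, with $g(\gamma,z)\in G$. For any p.m.p. action $G\act Y$, we let $\Gamma$ act on $Z\times Y$ by $\gamma(z,y)=(\gamma z,g(\gamma,z)y)$. We denote by $\mathcal Z$ the $\sigma$-algebra generated by the coordinate $z$, and by $\Ent$ the Shannon entropy.

\begin{lemma}\label{entropy}
Assume that the orbit equivalence relation of $\Gamma\act Z$ is sofic. Let $\Omega=Z\times K_1^G\times K_2^G$, where $K_1,K_2$ are standard probability spaces, and let $\mathcal Y$ be the $\sigma$-algebra generated by the first two coordinates. Let $\xi_n$ be finite partitions of $\Omega$ with $\Ent(\xi_n|\mathcal Z)\to0$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $\mathcal Y$ and all $\Gamma$-translates of $\xi_n$.

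Then $\|\E(f|\mathcal F_n)-\E(f|\mathcal Y)\|_1\to0$ for every $f\in L^1(\Omega)$.
\end{lemma}

{\it Proof.} View a point of $\Omega$ as a root $z\in Z$ together with independent labels in $K_1\times K_2$ on the orbit $Gz$. The group $\Gamma$ moves the root and leaves the labels in place. Enumerate $G$, and send $y\in Gz$ to $(gy,g)\in\Gamma z\times G$, where $g$ is the first element with $gy\in\Gamma z$. This injection depends only on the orbit $\Gamma z$. It exhibits $\Omega$ as a $\Gamma$-factor of the space of roots $z$ with independent labels in $K_1^G\times K_2^G$ on $\Gamma z$. The factor map commutes with integration over the second labels, so it suffices to prove the lemma for the larger space. After renaming $K_1$ and $K_2$, we may thus assume that the labels are indexed by $\Gamma z$.

For a finite set $D\subseteq\Gamma$, call a function {\it $D$-local} if it depends only on the labels at the points $(\gamma z)_{\gamma\in D}$ and on the atom containing $z$ in some finite partition of $Z$. We always take that partition fine enough to determine the coincidences among these points. Bounded local functions are dense in $L^1(\Omega)$, and $\E(\cdot|\mathcal Y)$ preserves locality. So the lemma follows from the next claim.

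{\bf Claim.} Let $f$ be a real $D$-local function with $|f|\leq1$ and $\E(f|\mathcal Y)=0$. Let $\xi$ be a finite partition. Let $\varphi:\Omega\to[-1,1]$ be measurable with respect to $\mathcal Y$ and the translates of $\xi$. Then
\[
\E(f\varphi)\leq|D|\sqrt{2\,\Ent(\xi|\mathcal Z)}.
\]

{\it Proof of the claim.} Regard $\xi$ as a finite valued function. By approximation, we may assume that $\varphi(\omega)=\Phi\big(\psi(\omega),(\xi(\gamma\omega))_{\gamma\in D'}\big)$, where $D'$ is finite, $|\Phi|\leq1$, and $\psi$ is finite valued, local and $\mathcal Y$-measurable. Keeping $\Phi$ fixed and approximating once more, we may assume that $\xi$ is local.

Take models $(V_k,\sigma_k)$ for a partition $\mathcal P$ that serves for $f$, $\psi$ and $\xi$, and put independent labels on $V_k$. For $v\in V_k$, define $f_v,\psi_v,\xi_v$ by the formulas for $f,\psi,\xi$, using the color of $v$ and the labels at the points $\sigma_k(\gamma)v$. If the coincidences among $(\sigma_k(\gamma)v)_{\gamma\in D}$ are not those prescribed by the color of $v$, put $f_v=0$ instead. Let $\varphi_v=\Phi(\psi_v,(\xi_{\sigma_k(\gamma)v})_{\gamma\in D'})$. By the definition of soficity,
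\begin{equation}\label{limits}
\frac1{|V_k|}\sum_v\E(f_v\varphi_v)\to\E(f\varphi)\quad\text{and}\quad\frac1{|V_k|}\sum_v\Ent(\xi_v)\to\Ent(\xi|\mathcal Z).
\end{equation}

Let $q$ be the law of $\Xi=(\xi_v)_{v\in V_k}$. For a possible value $i$ of $\Xi$, define $\varphi_v^i$ like $\varphi_v$, with $i$ in place of $\Xi$, and put $L_i=\sum_vf_v\varphi_v^i$. Given the first labels, the $\varphi^i_v$ are constants and $L_i$ has mean zero. Changing one second label changes $L_i$ by at most $2|D|$. The Azuma--Hoeffding inequality gives $\E e^{sL_i}\leq\exp(s^2|D|^2|V_k|/2)$ for $s>0$. By Jensen's inequality,
\[
s\,\E L_\Xi-\Ent(\Xi)=\E\log\big(q(\Xi)e^{sL_\Xi}\big)\leq\log\sum_iq(i)\,\E e^{sL_i}\leq\frac{s^2|D|^2|V_k|}2.
\]
Since $\Ent(\Xi)\leq\sum_v\Ent(\xi_v)$, we get from \eqref{limits} that $s\,\E(f\varphi)\leq\Ent(\xi|\mathcal Z)+s^2|D|^2/2$. Optimizing over $s$ proves the claim and the lemma. \hfill$\blacksquare$

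\section{Main technical result}

An {\it admissible pair} $(Z,\Gamma)$ for $G$ consists of a free p.m.p. action $G\act(Z,\zeta)$ and a countable subgroup $\Gamma$ of its full group such that
\begin{itemize}
\item the orbit equivalence relation of $\Gamma\act Z$ is sofic, and
\item some non-amenable subgroup $\Gamma_0<\Gamma$ acts freely on $Z$.
\end{itemize}
A cocycle $w:G\times X\to\Delta$ gives a cocycle for $\Gamma\act Z\times X$ by the formula $w(\gamma,(z,x))=w(g(\gamma,z),x)$. We put $a_t(\gamma)=\int a_t(g(\gamma,z))\,d\zeta(z)$. Again $a_t(\gamma)\to1$ as $t\to1$.

\begin{definition}\label{code}
Let $F\subseteq\Gamma$ be finite and $\eps>0$. An {\it $(F,\eps)$-code} for $w$ consists of a measurable map $\pi:Z\times X\to Z\times X$ with $\pi(\omega)\in\Gamma\omega$, and of finitely many elements $\gamma_i\in\Gamma$ and measurable sets $D_i\subseteq Z\times X$, subject to three conditions.
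\begin{enumerate}
\item The function $w(\gamma_i,\cdot)$ is constant on $D_i$, for each $i$.
\item The partition $\xi$ generated by the sets $D_i$ satisfies $\Ent(\xi|\mathcal Z)<\eps$.
\item Let $\mathcal G$ be the graph that joins $\omega$ to $\gamma_i\omega$ whenever $\omega\in D_i$. For each $\gamma\in F$, the points $\pi(\omega)$ and $\pi(\gamma\omega)$ lie in the same component of $\mathcal G$, for all $\omega$ outside a set of measure less than $\eps$.
\end{enumerate}
We call $w$ {\it compressible} if it has an $(F,\eps)$-code for all $F$ and $\eps$.
\end{definition}

The exceptional measures in (3) are subadditive under products and unchanged under inverses. So it is enough to check compressibility for the finite subsets of a generating set of $\Gamma$.

\begin{lemma}\label{maintech}
Let $(Z,\Gamma)$ be an admissible pair for $G$. There are a finite set $S\subseteq\Gamma$ and $\delta>0$ with the following property.

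Let $w:G\times X\to\Delta$ be a compressible cocycle into a countable group, and let $t\in[0,1]$. If $a_t(s)\geq1-\delta$ for all $s\in S$, then $a_{t^2}(\gamma)\geq\frac9{10}$ for all $\gamma\in\Gamma$.
\end{lemma}

\subsection{Outline of the proof of Lemma \ref{maintech}}
Write $x=tu+\sqrt{1-t^2}\,v$, with $u$ and $v$ independent. An observer who knows $u$ can guess $w(s,x)$ for $s\in S$, with a small probability of error. Suppose that the observer is also given a code. Then the exact values of $w$ are available between the points of a very sparse random set of ``seeds''.

To guess $w(\gamma,x)$, the observer walks from the two endpoints to seeds. Each path is long and will probably contain an error. However, a suitable signed average over all paths gives the right answer with probability $\frac{19}{20}$, however sparse the seeds are. This is because the signal lies near the top of the spectrum of a random walk operator, while non-amenability keeps the sampling noise away from the top. Finally, Lemma \ref{entropy} shows that the code told the observer almost nothing. So $w(\gamma,x)$ can be guessed from $u$ alone.

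\subsection{Proof of Lemma \ref{maintech}}
By Kesten's criterion, there is a finite symmetric set $S\subseteq\Gamma_0$ whose simple random walk operator on $\ell^2(\Gamma_0)$ has norm $\rho<1$. Put $\tau=\frac1{200}$ and $\delta=(1-\rho)\tau^2/4$. Let $w$ and $t$ satisfy the hypothesis, and fix $\gamma\in\Gamma$.

Let $\Omega=Z\times X\times X\times[0,1]^G$, with product measure $\Prob$ and points $\omega=(z,u,v,r)$. Let $\mathcal Y$ be the $\sigma$-algebra generated by $z,u,r$. Define two cocycles for $\Gamma\act\Omega$ by
\[
c(\alpha,\omega)=w\big(\alpha,(z,tu+\sqrt{1-t^2}\,v)\big)\quad\text{and}\quad\hat c(\alpha,\omega)=w(\alpha,(z,u)).
\]
The cocycle $\hat c$ is $\mathcal Y$-measurable, and $\Prob(c(s,\cdot)\neq\hat c(s,\cdot))\leq\delta$ for $s\in S$.

{\bf Claim.} For every $\eps\in(0,\delta)$ there is a finite partition $\xi$ of $\Omega$ with $\Ent(\xi|\mathcal Z)<2\eps$ and the following property. Let $\mathcal F$ be generated by $\mathcal Y$ and the $\Gamma$-translates of $\xi$. Then $c(\gamma,\cdot)$ agrees with an $\mathcal F$-measurable function on a set of measure at least $\frac{19}{20}$.

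We first deduce the lemma. Let $\mathcal F_n$ be given by the claim for a sequence $\eps_n\to0$. For $d\in\Delta$, let $f_d$ be the indicator of the set $\{c(\gamma,\cdot)=d\}$. The claim gives $\E\max_d\E(f_d|\mathcal F_n)\geq\frac{19}{20}$. By Lemma \ref{entropy} and dominated convergence,
\[
\sum_d\|\E(f_d|\mathcal F_n)-\E(f_d|\mathcal Y)\|_1\to0.
\]
Hence $\E\max_d\E(f_d|\mathcal Y)\geq\frac{19}{20}$. Two copies of $tu+\sqrt{1-t^2}\,v$ that are independent given $u$ have correlation $t^2$ in each coordinate. Therefore
\[
a_{t^2}(\gamma)=\E\sum_d\E(f_d|\mathcal Y)^2\geq\Big(\frac{19}{20}\Big)^2>\frac9{10}.
\]

{\it Proof of the claim.} We proceed in three steps.

{\it Step 1: the seeds.} Take an $(S\cup\{\gamma\},\eps)$-code, and lift it to $\Omega$ along the map $\omega\mapsto(z,tu+\sqrt{1-t^2}\,v)$. This map is bijective on $\Gamma$-orbits. We keep the notation $\pi,\gamma_i,D_i,\mathcal G$. Write $\omega\sim\omega'$ if $\pi(\omega)$ and $\pi(\omega')$ lie in the same component of $\mathcal G$. This is an equivalence relation, whose classes $[\omega]$ are contained in $\Gamma$-orbits.

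Choose finitely many disjoint sets $W_k$ and elements $\alpha_k\in\Gamma$ such that, on $W_k$, we have $\pi(\omega)=\alpha_k\omega$ and $c(\alpha_k,\cdot)$ is constant. We can arrange that these sets do not depend on $r$, and that $W=\bigcup_kW_k$ has measure at least $1-\tau^2$. For $p\in(0,1)$, put
\[
U=\{\omega\mid r(1)<p\},\qquad A_k=W_k\cap U,\qquad A=W\cap U.
\]
Let $\xi$ be the partition generated by the sets $D_i$ and $A_k$. Fix $p$ so small that $\Ent(\xi|\mathcal Z)<2\eps$. For all $\alpha\in\Gamma$ and $d\in\Delta$ we have
\begin{equation}\label{known}
\{\omega\in A\mid\alpha\omega\in A,\ \alpha\omega\sim\omega,\ c(\alpha,\omega)=d\}\in\mathcal F.
\end{equation}
Indeed, membership in this set is witnessed by a step from $\omega$ to $\pi(\omega)$, a path in $\mathcal G$, and a step from $\pi(\alpha\omega)$ to $\alpha\omega$. There are countably many possibilities for the indices and directions of the steps, and each of them determines the value of $c$. Each occurs on a finite intersection of translates of the sets $D_i,A_k$ with a set of the form $\{\alpha z=\alpha'z\}\in\mathcal Z$.

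{\it Step 2: removing the sampling noise.} Let $\mathcal H$ be the space of square integrable real functions $f(\omega,C,d)$, where $\omega\in\Omega$, $C$ is a $\sim$-class contained in $\Gamma\omega$, and $d\in\Delta$. The last two variables carry counting measure. For $\alpha\in\Gamma$, define an orthogonal operator on $\mathcal H$ by
\[
(V_\alpha f)(\omega,C,d)=f\big(\alpha\omega,\;C,\;\hat c(\alpha,\omega)\,d\,c(\alpha,\omega)^{-1}\big).
\]
We have $V_\alpha V_\beta=V_{\beta\alpha}$, so $P=|S|^{-1}\sum_{s\in S}V_s$ is a self-adjoint contraction.

Let $f_0$ be the indicator of $\{C=[\omega],\ d=1\}$. This is a unit vector, and
\[
\langle V_sf_0,f_0\rangle=\Prob\big(s\omega\sim\omega\text{ and }c(s,\omega)=\hat c(s,\omega)\big)\geq1-2\delta\quad\text{for }s\in S.
\]
So the spectral measure of $P$ at $f_0$ gives mass at most $4\delta/(1-\rho)=\tau^2$ to the interval $[-1,\frac{1+\rho}2]$. Choose a real polynomial $h$ with
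\[
0\leq h\leq1\text{ on }[-1,1],\qquad h\leq\tau\sqrt p\text{ on }[-1,\rho],\qquad h\geq1-\tau\text{ on }[\tfrac{1+\rho}2,1].
\]
Then $\|h(P)f_0-f_0\|\leq2\tau$, and therefore
\begin{equation}\label{signal}
\|h(P)(1_Wf_0)-f_0\|\leq3\tau.
\end{equation}

The relation $\sim$ is lifted from the coordinates $(z,u,v)$. So the functions that do not depend on $r$ form a closed subspace $\mathcal H_0\subseteq\mathcal H$. It is invariant under all $V_\alpha$ and contains $1_Wf_0$. For $\alpha\in\Gamma_0$, let $\chi_\alpha(\omega)=p^{-1}1_U(\alpha\omega)-1$. Since $\Gamma_0$ acts freely on $Z$, these variables are independent given $(z,u,v)$, with mean zero and variance $p^{-1}-1$. Thus the subspaces $\chi_\alpha\mathcal H_0$ are pairwise orthogonal. Moreover, $V_s$ maps $\chi_\alpha\mathcal H_0$ isometrically onto $\chi_{\alpha s}\mathcal H_0$. Taking norms of components and comparing with the random walk on $\Gamma_0$, we see that $P$ has norm at most $\rho$ on $\bigoplus_{\alpha\in\Gamma_0}\chi_\alpha\mathcal H_0$. Hence
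\begin{equation}\label{noise}
\|h(P)(\chi_11_Wf_0)\|\leq\tau\sqrt p\;\|\chi_1\|_2\leq\tau.
\end{equation}
Put $\eta=p^{-1}h(P)(1_Af_0)$. Since $p^{-1}1_A=1_W+\chi_11_W$, inequalities \eqref{signal} and \eqref{noise} give $\|\eta-f_0\|\leq4\tau$.

{\it Step 3: reading off the cocycle.} For $d\in\Delta$, define
\[
\Phi_d(\omega)=\sum_{C}\sum_{e\in\Delta}\eta(\omega,C,e)\;\eta\big(\gamma\omega,\,C,\,d\,e\,c(\gamma,\omega)^{-1}\big).
\]
We check that $\Phi_d$ is $\mathcal F$-measurable. Write $h(P)=\sum_\alpha h_\alpha V_\alpha$, a finite sum. The function $V_\alpha(1_Af_0)(\omega,\cdot,\cdot)$ vanishes unless $\alpha\omega\in A$. In that case it is the indicator of the point $([\alpha\omega],\hat c(\alpha,\omega)^{-1}c(\alpha,\omega))$. By the cocycle identity, $\Phi_d(\omega)$ is thus the sum of $p^{-2}h_\alpha h_\beta$ over the pairs $(\alpha,\beta)$ such that
\[
\alpha\omega,\beta\gamma\omega\in A,\qquad\alpha\omega\sim\beta\gamma\omega,\qquad c(\beta\gamma\alpha^{-1},\alpha\omega)=\hat c(\beta,\gamma\omega)\,d\,\hat c(\alpha,\omega)^{-1}.
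\]
These conditions define a set in $\mathcal F$, by \eqref{known} and because $\hat c$ is $\mathcal Y$-measurable.

If we replace $\eta$ by $f_0$ in the definition of $\Phi_d$, we obtain the indicator of the set $\{\gamma\omega\sim\omega,\ c(\gamma,\omega)=d\}$. Call $\omega$ {\it good} if $\|(\eta-f_0)(\omega,\cdot,\cdot)\|_2\leq\frac15$. The other points have measure at most $25(4\tau)^2=\frac1{100}$. If $\omega$ and $\gamma\omega$ are good, then by the Cauchy--Schwarz inequality the replacement changes $\Phi_d(\omega)$ by at most $\frac{11}{25}<\frac12$, for every $d$. If also $\gamma\omega\sim\omega$, then $c(\gamma,\omega)$ is the unique $d$ with $\Phi_d(\omega)>\frac12$. This happens outside a set of measure at most $\frac2{100}+\eps<\frac1{20}$. The claim follows. \hfill$\blacksquare$

\section{Proof of Theorem \ref{A}}

\subsection{A growth lemma}
A group is {\it inner amenable} if it carries an atomless conjugation invariant mean. The following lemma is our version of the argument of \cite[Lemma 3.1]{GITD16}. It does not use amenability of $N$.

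\begin{lemma}\label{growth}
Let $G$ be non-amenable and not inner amenable, and let $N<G$ be an infinite normal subgroup. Let $w:G\times X\to\Delta$ be a cocycle into a countable group, and let $\eps>0$.

Then there are finite symmetric sets $Q\subseteq G$ and $T\subseteq\Delta$ such that, for every $j\geq1$, the set
\[
N_j(x)=\{n\in N\cap Q^{2j+1}\mid w(n,x)\in T^{2j+1}\}
\]
has at least $4^j$ elements for all $x$ outside a set of measure at most $\eps+4^{-j}$.
\end{lemma}

{\it Proof.} The union of the finite conjugacy classes of $G$ is finite. Otherwise, uniform measures on larger and larger finite invariant sets would accumulate at an atomless invariant mean. So the set $N'$ of elements of $N$ with infinite conjugacy class in $G$ is non-empty. A conjugation invariant mean on $N'$ would be atomless, so $\ell^2(N')$ has no almost invariant vectors. Neither has $L^2(X)\ominus\mathbb C1$, because it embeds in a multiple of the regular representation of $G$.

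Put $\theta=\min(\frac1{16},\frac\eps8)$. Taking a high power of a lazy random walk, we find a finitely supported probability measure $\nu$ on $G$ that acts with norm at most $\theta$ on both spaces. Fix $n_0\in N'$, and let $Q$ be a finite symmetric set containing $n_0$ and the support of $\nu$. Choose a finite symmetric $T$ such that
\[
X'=\{x\in X\mid w(g,x)\in T\text{ for all }g\in Q\}
\]
has measure at least $1-\theta$.

Let $G$ act on $X\times N'$ by $g(x,n)=(gx,gng^{-1})$. For a measurable function $K:X\times N'\to[0,\infty)$, define its two marginals by
\[
r_K(x)=\sum_nK(x,n)\quad\text{and}\quad s_K(x)=\sum_nK(n^{-1}x,n).
\]
Both have integral $\|K\|_1$ and depend equivariantly on $K$. Write $\nu*K$ for the $\nu$-average of the translates of $K$. Applying the bound on $\ell^2(N')$ to the function $n\mapsto\|K(\cdot,n)\|_2$, we get $\|\nu*K\|_2\leq\theta\|K\|_2$.

We construct functions $K_j\geq0$, for $j\geq0$, such that
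\begin{enumerate}
\item[(a)] $K_j(x,n)>0$ only if $n\in N_j(x)$,
\item[(b)] both marginals of $K_j$ are at most $1$, and $\|K_j\|_1\geq1-4\theta$,
\item[(c)] $\|K_j\|_2\leq8^{-j}$.
\end{enumerate}
Let $K_0$ be the indicator of $X'\times\{n_0\}$. Given $K_j$, put $K'(x,n)=K_j(x,n)1_{X'}(x)1_{X'}(nx)$. By (b), we have $\|K'\|_1\geq1-6\theta\geq\frac12$. Define
\[
L=\frac{\nu*K'}{\|K'\|_1}\quad\text{and}\quad K_{j+1}(x,n)=\frac{L(x,n)}{\max\{1,\,r_L(x),\,s_L(nx)\}}.
\]
Property (a) passes to $K_{j+1}$ because of the identity
\[
w(gng^{-1},gx)=w(g,nx)\,w(n,x)\,w(g,x)^{-1}.
\]
Property (c) passes to $K_{j+1}$ because $\|L\|_2\leq2\theta\|K_j\|_2$. The marginals of $K_{j+1}$ are at most $1$ by construction. Finally, $\|L\|_1=1$, and the bound on $L^2(X)\ominus\mathbb C1$ gives $\|r_L-1\|_2\leq2\theta$ and $\|s_L-1\|_2\leq2\theta$. Therefore
\[
1-\|K_{j+1}\|_1\leq\int(r_L-1)_+\,d\mu+\int(s_L-1)_+\,d\mu\leq4\theta.
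\]
So (b) holds again, with the same constant.

By (b), we have $r_{K_j}\geq\frac12$ outside a set of measure $8\theta\leq\eps$. By (c), we have $\sum_nK_j(x,n)^2\leq16^{-j}$ outside a set of measure $4^{-j}$. Where both inequalities hold, (a) and the Cauchy--Schwarz inequality give $|N_j(x)|\geq16^j/4\geq4^j$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{A}}
A Bernoulli action restricts to a Bernoulli action of any infinite subgroup. So the last assertion follows from the first by Lemma \ref{untwist}(2). Let $G$ be non-amenable, $N<G$ an infinite amenable normal subgroup, and $w:G\times X\to\Delta$ a cocycle. Bernoulli actions of non-amenable inner amenable groups are cocycle superrigid with countable targets by \cite[Theorem 11]{TD14}. We may thus assume that $G$ is not inner amenable.

The group $G/N$ is non-amenable. By the theorem of Gaboriau and Lyons \cite{GL09}, there is a free p.m.p. action of $\mathbb F_2=\langle a,b\rangle$ on $Z_0=[0,1]^{G/N}$ whose orbits lie in those of the shift action of $G/N$. Let $G$ act diagonally on $Z=Z_0\times[0,1]^G$. This action is free. For $\gamma\in\{a,b\}$, choose a measurable map $g_\gamma:Z_0\to G$ with $\gamma z_0=g_\gamma(z_0)z_0$, and put
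\[
\gamma(z_0,z_1)=(\gamma z_0,\;g_\gamma(z_0)z_1).
\]
This defines a free action of $\mathbb F_2$ on $Z$ by elements of the full group. Let $\Gamma$ be the subgroup of the full group generated by $N$, $a$ and $b$.

Let $\mathcal E$ be the orbit equivalence relation of $N\act Z$. Since $N$ is normal and acts trivially on $Z_0$, the group $\mathbb F_2$ normalizes $\mathcal E$. For $\gamma\in N\cup\{a,b\}$, the relation $\mathcal E_\gamma$ generated by $\mathcal E$ and $\gamma$ is therefore either $\mathcal E$ or an extension of $\mathcal E$ by $\mathbb Z$. It is amenable, hence hyperfinite \cite{CFW81}.

{\bf Claim 1.} The pair $(Z,\Gamma)$ is admissible.

{\it Proof of Claim 1.} We must show that the orbit equivalence relation $\mathcal Q$ of $\Gamma$ is sofic. Non-trivial elements of $\mathbb F_2$ move almost every $z_0$, so $\mathcal Q=\mathcal E\rtimes\mathbb F_2=\mathcal E_a*_{\mathcal E}\mathcal E_b$. Soficity of such amalgams is known (see \cite{Pa11,Po14}), and we recall the argument in this case.

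By \cite{Pa11}, a p.m.p. equivalence relation is sofic exactly when its von Neumann algebra has a trace preserving embedding into a matrix ultraproduct that sends the Cartan subalgebra to diagonal matrices and the full group to permutations. For a hyperfinite relation such an embedding exists, and any two into the same ultraproduct are conjugate by a permutation \cite{Pa11}. Fix one for $\mathcal E$. By uniqueness, the automorphisms of $L(\mathcal E)$ given by $a$ and $b$ are implemented by permutations. Tensor these with the images of $a$ and $b$ in a sofic approximation of $\mathbb F_2$. This gives the required embedding of $L(\mathcal E)\rtimes\mathbb F_2=L(\mathcal Q)$. \hfill$\square$

{\bf Claim 2.} The cocycle $w$ is compressible.

{\it Proof of Claim 2.} Let $F\subseteq N\cup\{a,b\}$ be finite and $\eps>0$. Let $Q$ and $T$ be given by Lemma \ref{growth} for $\eps/8$. Choose a finite set $T'\subseteq\Delta$ such that, for each $\gamma\in F$, we have $w(\gamma,\cdot)\in T'$ outside a set of measure $\eps/4$.

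For $j\geq1$, let $B\subseteq Z\times X$ be the set where $z_1(1)<2^{-j}$. Let $W$ be the set of $\omega=(z,x)$ such that $n\omega\in B$ for some $n\in N_j(x)$. Since $z_1$ is independent of $x$, the complement of $W$ has measure at most
\[
\eps/8+4^{-j}+(1-2^{-j})^{4^j}.
\]
This is less than $\eps/4$ for large $j$. For $\omega\in W$, put $\pi(\omega)=n\omega$, where $n$ is the first such element in a fixed enumeration of $N$. Put $\pi(\omega)=\omega$ otherwise.

Fix $\gamma\in F$. The points $\pi(\omega)$ and $\pi(\gamma\omega)$ are equivalent under the lift of $\mathcal E_\gamma$ to $Z\times X$, which is hyperfinite. So they are equivalent under some subrelation $\mathcal K$ with finite classes, for all $\omega$ outside a set of measure $\eps/4$. Let $W_\gamma$ be the set of $\omega$ such that
\[
\omega,\gamma\omega\in W,\qquad w(\gamma,\omega)\in T',\qquad(\pi(\omega),\pi(\gamma\omega))\in\mathcal K.
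\]
Its measure exceeds $1-\eps$. The directed edges from $\pi(\omega)$ to $\pi(\gamma\omega)$, for $\omega\in W_\gamma$, form a graph on $B$ with finite components. Ignoring directions, choose measurably a spanning tree in each component. Call the resulting forest $\mathcal G_\gamma$.

An edge of $\mathcal G_\gamma$ goes from a point $\omega'$ to $\alpha\omega'$, where $\alpha=n'\gamma n^{-1}$ with $n,n'\in N\cap Q^{2j+1}$. By the cocycle identity, $d=w(\alpha,\omega')$ lies in $T^{2j+1}T'T^{2j+1}$. Assign to each edge one such label $(\alpha,d)$. The number $M$ of possible labels is at most $e^{Cj}$, with $C$ independent of $j$. Let $D_{\gamma,\alpha,d}$ be the set of initial points of the edges labeled $(\alpha,d)$. A finite tree has fewer edges than vertices. So, by invariance of the measure, the measures of these $M$ sets add up to at most that of $B$, which is $2^{-j}$.

A set of measure $q$ generates a partition of entropy at most $q\log(e/q)$. This function is concave and increasing on $[0,1]$. Hence the partition generated by all the sets $D_{\gamma,\alpha,d}$, for $\gamma\in F$, has entropy at most
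\[
|F|\,2^{-j}\,(1+Cj+j\log2).
\]
This is less than $\eps$ for large $j$. For $\omega\in W_\gamma$, the points $\pi(\omega)$ and $\pi(\gamma\omega)$ lie in the same component of $\mathcal G_\gamma$. So $\pi$ and the pairs $(\alpha,D_{\gamma,\alpha,d})$ form an $(F,\eps)$-code. \hfill$\square$

Let $S$ and $\delta$ be given by Lemma \ref{maintech}. For large $m$, the number $t=\cos(\frac\pi{2m})^{1/2}$ satisfies $a_t(s)\geq1-\delta$ for all $s\in S$. Lemma \ref{maintech} gives $a_{t^2}(n)\geq\frac9{10}$ for all $n\in N$. By Lemma \ref{untwist}(1), the restriction of $w$ to $N$ untwists. An infinite normal subgroup is wq-normal, so $w$ untwists by Lemma \ref{untwist}(2). \hfill$\blacksquare$

\section{Proof of Theorem \ref{B}}

Let $G\act(Z,\zeta)$ be a free p.m.p. action whose orbit equivalence relation $\mathcal Q$ is sofic and has cost one. Since $G$ is non-amenable, the pair $(Z,G)$ is admissible.

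\begin{lemma}\label{finite}
Every cocycle $w:G\times X\to\Delta$ into a finite group is compressible with respect to $(Z,G)$.
\end{lemma}

{\it Proof.} Let $F\subseteq G$ be finite and $\eps>0$. Choose $\beta>0$ with $2\beta\log|\Delta|<\eps$. The orbits are infinite, so there is a set $A\subseteq Z$ with $\zeta(A)<\beta$ that meets almost every orbit. By the induction formula \cite[Proposition II.6]{Ga00}, the cost of $\mathcal Q|A$ for the unnormalized measure $\zeta|A$ equals $\zeta(A)$. Thus $\mathcal Q|A$ is generated by restrictions of elements $g_i\in G$ to sets $E_i\subseteq A$, $i\geq1$, with $\sum_i\zeta(E_i)<2\beta$.

Choose a measurable map $z\mapsto h(z)\in G$ with $h(z)z\in A$, and put $\pi(z,x)=h(z)(z,x)$. For $i\leq k$ and $d\in\Delta$, let
\[
D_{i,d}=E_i\times\{x\in X\mid w(g_i,x)=d\}.
\]
If $k$ is large enough, then $\pi$ and the pairs $(g_i,D_{i,d})$ satisfy condition (3) of Definition \ref{code}. Condition (1) is clear. Over a given $z$, the partition $\xi$ generated by the sets $D_{i,d}$ has at most $|\Delta|^{l(z)}$ atoms, where $l=\sum_i1_{E_i}$. So $\Ent(\xi|\mathcal Z)\leq2\beta\log|\Delta|<\eps$. \hfill$\blacksquare$

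\subsection{Proof of Theorem \ref{B}}
Let $w:G\times X\to\Delta$ be a cocycle, with $\Delta$ countable and residually finite. Choose decreasing finite index normal subgroups $\Delta_k<\Delta$ with trivial intersection. Let $a_t^k$ be the function $a_t$ associated with the image of $w$ in $\Delta/\Delta_k$. Then $a^k_t(g)$ decreases to $a_t(g)$ as $k\to\infty$, for all $t$ and $g$.

Let $S$ and $\delta$ be given by Lemma \ref{maintech}. They do not depend on the target group. Fix $m$ such that $t=\cos(\frac\pi{2m})^{1/2}$ satisfies $a_t(s)\geq1-\delta$ for all $s\in S$. Then $a^k_t(s)\geq1-\delta$ for all $k$. By Lemmas \ref{finite} and \ref{maintech}, we have $a^k_{t^2}(g)\geq\frac9{10}$ for all $k$ and all $g\in G$. Letting $k\to\infty$ gives $a_{t^2}(g)\geq\frac9{10}$ for all $g\in G$. By Lemma \ref{untwist}(1), $w$ untwists. \hfill$\blacksquare$

\section{Proofs of Corollaries \ref{C} and \ref{D}}\label{OE}

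The passage from cocycles to orbit equivalence is standard \cite{Po05,Fu07}. We use the following special case of \cite[Lemma 6.1]{GITD16}.

\begin{lemma}\label{conj}
Let $G\act(X,\mu)$ and $\Delta\act(Y,\nu)$ be free ergodic p.m.p. actions. Let $\theta_0:X\to Y$ and $\psi:Y\to X$ be nonsingular maps and $\lambda:G\to\Delta$ a homomorphism. Assume that $\theta_0(gx)=\lambda(g)\theta_0(x)$ and $\psi(\Delta\theta_0(x))\subseteq Gx$, for all $g\in G$ and almost every $x$.

Then $\ker\lambda$ is finite. If it is trivial, then $\Delta\act Y$ is induced from an action of $\lambda(G)$ that is conjugate to $G\act X$. In that case $[\Delta:\lambda(G)]\,\nu(\theta_0(C))=\mu(C)$ for every measurable set $C$ on which $\theta_0$ is injective.
\end{lemma}

\subsection{Proof of Corollary \ref{C}}
Let $\theta$ be a stable orbit equivalence. By ergodicity, $\theta$ and its inverse extend to nonsingular maps $\theta:X\to Y$ and $\psi:Y\to X$ that send orbits into orbits. The formula $\theta(gx)=w(g,x)\theta(x)$ defines a cocycle. By Theorem \ref{A}, we can write $w(g,x)=\varphi(gx)\lambda(g)\varphi(x)^{-1}$ with $\lambda$ a homomorphism. Lemma \ref{conj} applies to $\theta_0(x)=\varphi(x)^{-1}\theta(x)$. The kernel of $\lambda$ is finite and normal, hence trivial. This proves the first assertion.

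If $\theta$ is an orbit equivalence, take a non-null set $C$ on which $\varphi$ is constant. Then $\theta_0$ is injective on $C$ and $\nu(\theta_0(C))=\mu(C)$. So $\lambda(G)=\Delta$, and the actions are conjugate.

Finally, $\mathbb Z\wr\mathbb F_2$ is non-amenable and torsion-free, and it has the infinite abelian normal subgroup $\bigoplus_{\mathbb F_2}\mathbb Z$. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{D}}
The preceding proof untwists a single cocycle, whose target is $\Delta$. When $\Delta$ is residually finite, Theorem \ref{B} can be used in place of Theorem \ref{A}. \hfill$\blacksquare$

\end{document}
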